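\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{bbm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\1}{\mathbbm{1}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Periodic order at positive temperature]{Periodic order at positive temperature\\ for a three-dimensional liquid drop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional liquid drop model with a uniform background and unscreened Coulomb repulsion, discretized on a cubic lattice, has long-range periodic slab order at low positive temperature. This holds for all densities near $1/2$ and for every mesh that is nearly commensurate with the optimal slab width. The proof uses neither reflection positivity nor a cluster expansion.
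\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this paper is the energy functional
\begin{equation}\label{eq:energy}
\mathcal I[E] := \per E + \gamma \int_\Lambda\int_\Lambda \frac{(\1_E(x)-\rho)(\1_E(y)-\rho)}{4\pi|x-y|}\,dx\,dy
\end{equation}
for subsets $E$ of the cube $\Lambda=[0,L)^3$, where $\gamma>0$ and $\rho\in(0,1)$. In order to introduce a temperature we take $L\in\N$ and admit only unions of unit cubes $x+[0,1)^3$ with $x\in\Z^3$. On such sets, with prescribed volume $|E|=N_L$, we consider the Gibbs measure
\begin{equation}\label{eq:gibbs}
\PP_L(E) := Z_L^{-1} e^{-\beta\mathcal I[E]} \,.
\end{equation}
In terms of the spins $\sigma=2\cdot\1_E-1$, this is the nearest neighbor Ising ferromagnet, frustrated by the Coulomb interaction between uniformly charged cubes.

The functional \eqref{eq:energy} describes nuclear matter in a uniform sea of electrons. It predicts a sequence of `pasta phases' \cite{RPW,HSY}, among them a periodic array of slabs when $\rho$ is close to $1/2$. Lattice versions such as \eqref{eq:gibbs} are also standard models of frustrated phase separation, and numerical and mean-field studies indicate slab order at low temperature \cite{LEFK,GTV}.

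At zero temperature a good deal is known. Frank and Lieb \cite{FL}, following Ren and Wei \cite{RW}, solved the one-dimensional version of \eqref{eq:energy}. They name the emergence of periodic structures in three-dimensional Coulomb systems as the open problem behind such models. For rapidly decaying repulsion, slabs were shown to be ground states in \cite{GS,DR}. Recently Reggiani \cite{R} proved that slabs minimize the continuum Coulomb energy at $\rho=1/2$, on tori and in Neumann boxes compatible with the optimal width.

Much less is known at positive temperature. One-dimensional Coulomb systems remain periodic \cite{K,BL,AM}, and the three-dimensional lattice Coulomb gas has checkerboard order by reflection positivity \cite{FILS}. A competing ferromagnetic term spoils that argument, and the existence of striped Gibbs states for competing interactions is posed as a problem by Giuliani, Lebowitz and Lieb \cite{GLL}. The Pirogov--Sinai theory \cite{PS,Z} and its extension \cite{P} require fast decay, whereas the interaction in \eqref{eq:gibbs} is not even summable. A contour can carry a net charge and then interacts with all other contours. Moreover, slabs with different orientations are related by a rotation, which does not map the interior of a contour to itself.

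Our result is that slab order nevertheless survives. Given $h\in\N$, the \emph{slab states} are the $6h$ configurations
$$
q_x = (-1)^{\lfloor (x_i-j)/h\rfloor}, \qquad i\in\{1,2,3\},\quad j\in\{0,\ldots,2h-1\}.
$$
We say that a site $x$ has \emph{type} $q$ if $\sigma_z=q_z$ for all $z$ with $|z-x|_\infty\le 4h$. A site has at most one type. We abbreviate
$$
\theta := \beta^{-1}+|\rho-\tfrac12| \,.
$$

\begin{theorem}\label{main}
For every $h\in\N$ there are $\delta,\beta_0,C>0$ with the following property. Let
$$
|\gamma-24h^{-3}|\le\delta,\qquad |\rho-\tfrac12|\le\delta,\qquad \beta\ge\beta_0,
$$
and let $N_L=\rho L^3+o(L^2)$. Then for every $y\in\Z^3$,
\begin{equation}\label{eq:main}
\liminf_{L\to\infty} \frac1{L^3}\sum_{x\in\Lambda\cap\Z^3} \PP_L\big(x \text{ and } x+y \text{ have the same type}\big) \ge 1-C\theta \,.
\end{equation}
The same holds for the Gibbs measure without the volume constraint.
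\end{theorem}

The point is that $C$ does not depend on $y$. Thus both the orientation and the position of the slabs are correlated over arbitrary distances, although no boundary condition or external field favors a slab state.

According to \cite{FL}, the optimal slab width at $\rho=1/2$ is $(24/\gamma)^{1/3}$. Using cubes of side $a$ amounts to replacing $(\gamma,\beta)$ by $(\gamma a^3,\beta a^2)$. Therefore the theorem applies to \emph{every} $\gamma>0$ and to every mesh that divides the optimal width, or nearly does so. The density $\rho$ may be irrational.

\begin{corollary}\label{bragg}
The constants in Theorem \ref{main} can be chosen so that, in addition, the following holds.
\begin{enumerate}
\item With $T(n)=1-2h^{-1}\dist(n,2h\Z)$ one has, for every $y\in\Z^3$,
$$
\limsup_{L\to\infty}\Big| \frac1{L^3}\sum_{x:\ x,x+y\in\Lambda}\E_L[\sigma_x\sigma_{x+y}] - \frac13\sum_{i=1}^3T(y_i)\Big| \le C\theta \,.
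$$
\item Let $\PP$ be a weak limit point of the averages of $\PP_L$ over translations. Then $\PP$ has $6h$ mutually singular, $2h\Z^3$-periodic components $\PP_q$, of total weight at least $1-C\theta$, with $\PP_q(\sigma_x\neq q_x)\le C\theta$ for all $x$.
\end{enumerate}
\end{corollary}

So there are Bragg peaks, and both the translation and the rotation symmetry of the lattice are broken. Apart from the checkerboard order mentioned above, we know of no earlier proof of periodic order at positive temperature for a three-dimensional lattice Coulomb gas.

Let us state what is not proved. We do not treat meshes far from commensurability, and we do not classify all Gibbs states. The constants are not uniform in $h$. Indeed, in the rotation invariant continuum one expects slabs to behave like a smectic \cite{PP}, whose positional order is destroyed by thermal fluctuations.

The proof has three ingredients. First, we write the energy as a finite range Hamiltonian that satisfies a Peierls condition, plus the Coulomb energy of charges located at the defects. The inequality behind this is a coordinatewise version of Reggiani's argument \cite{R}. Second, we screen the electric field by random spin flips. Screening constructions go back to \cite{ACO,SS,AS}, and the use of Newton's theorem and averaging to remove interactions goes back to \cite{LL}. Here only the \emph{mean} of the field is confined, which suffices to make independent pieces non-interacting. Third, we compare different slab states in the same, arbitrarily shaped, region. The induction is modeled on \cite{Z}, but Shearer's entropy inequality \cite{CGFS}, applied to a random partition of `dead leaves' type \cite{M}, takes the place of the cluster expansion.

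These three steps are carried out in Sections \ref{sec:inequality}, \ref{sec:screening} and \ref{sec:bc}, respectively. Theorem \ref{main} and Corollary \ref{bragg} are deduced in Section \ref{sec:td}.

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The main inequality}\label{sec:inequality}

From now on $h$ is fixed, $R=4h$, and $c,C$ denote positive constants depending only on $h$. We set $g=\gamma/4$, $m=2\rho-1$, $G(x)=(4\pi|x|)^{-1}$ and
$$
\|\nu\|_{-1}^2=\int \nu\, G*\nu\,dx=\min\big\{\|\xi\|_2^2:\ \dv\xi=\nu\big\}.
$$
The Coulomb term in \eqref{eq:energy} is $g\|u\|_{-1}^2$ with $u=(\sigma-m)\1_\Lambda$.

A \emph{configuration} is a map $\sigma:\Z^3\to\{\pm1\}$, which we also regard as a step function on $\R^3$. Sites are identified with their unit cubes, and $\#A$ is the number of sites in $A$. Distances and neighborhoods refer to the maximum norm. A site without a type is a \emph{defect}, and $\cD(\sigma)$ is the set of defects. Two neighboring sites that are not defects have the same type.

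Let $\eta$ be the uniform probability measure on the Euclidean sphere of radius $h$. Its projection on an axis is uniform on $[-h,h]$, so
\begin{equation}\label{eq:arch}
\eta*q=0\qquad\text{for every slab state } q.
\end{equation}
By Newton's theorem the integrable function $K=G-\eta*\eta*G$ vanishes for $|x|>2h$. Moreover,
$$
\|u\|_{-1}^2=\int u\,K*u\,dx+\|\eta*u\|_{-1}^2,\qquad \hat K(k)=\frac1{|k|^2}\Big(1-\frac{\sin^2(h|k|)}{h^2|k|^2}\Big),
$$
and $\hat K(0)=h^2/3$. With $e=1/h+gh^2/12$ we define
$$
\varphi_z(\sigma)=\tfrac12\#\{z':|z'-z|=1,\ \sigma_{z'}\ne\sigma_z\}+g\int_{z+[0,1)^3}\sigma\,K*\sigma\,dx-\tfrac23gmh^2\sigma_z-e ,
$$
and we let $\Phi_x$ be the average of $\varphi_z$ over $z\in x+\{0,\ldots,2h-1\}^3$.

The function $\Phi_x$ is bounded and depends only on the spins within distance $R$ of $x$. For a slab state, $K*q$ is the periodic Coulomb potential of $q$, by \eqref{eq:arch}, and $q\,K*q$ has mean $h^2/12$. Hence $\Phi_x(\sigma)=0$ unless $x$ is a defect. However $\sigma$ is extended outside $\Lambda$, we have, uniformly in $\sigma$,
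\begin{equation}\label{eq:split}
\mathcal I[E]=e'L^3+\sum_{x\in\Lambda}\Phi_x(\sigma)+g\|\eta*u\|_{-1}^2+O(L^2),\qquad e'=e+\tfrac13gm^2h^2 .
\end{equation}
For configurations with finitely many defects we put $H(\sigma)=\sum_x\Phi_x(\sigma)$. This is invariant under translations and under permutations of the coordinates.

\begin{proposition}\label{peierls}
There is a $c_0>0$ such that, if $|g-6h^{-3}|$ and $|m|$ are small enough, then $H(\sigma)\ge c_0\,\#\cD(\sigma)$ for all $\sigma$ with finitely many defects.
\end{proposition}

\begin{proof}
Since $\Phi_x$ is continuous in $(g,m)$ and vanishes off the defects, we may assume that $g=6/h^3$ and $m=0$. Then $e=gh^2/4$. As $\sigma$ is a slab state outside a finite set, we may place it on a torus $\mathbb T$ whose side is a large multiple of $2h$. We normalize the Fourier coefficients so that $\sum_k|\hat\sigma(k)|^2=|\mathbb T|$, and we write $t=hk/2$.

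Let $P_i$ be the area of the interfaces normal to $e_i$, and let
$$
D_i(s)=|\{x\in\mathbb T:\ \sigma(x+se_i)\ne\sigma(x)\}|=\sum_k\sin^2(sk_i/2)|\hat\sigma(k)|^2 .
$$
With $\psi(a)=(a-\sin^2\sqrt a)/a^2$ we have
\begin{equation}\label{eq:Ai}
J_i:=\int_0^h(h-s)\big(sP_i-D_i(s)\big)\,ds=\frac{h^3}6P_i-\frac{h^2}4\sum_kt_i^2\psi(t_i^2)|\hat\sigma(k)|^2
\end{equation}
and
$$
\hat K(k)=\frac{h^2}4\Big(1-|t|^2\psi(|t|^2)+\psi(|t|^2)\cos^2|t|\Big).
$$
Combining these formulas gives the identity
\begin{equation}\label{eq:identity}
H(\sigma)=g\sum_{i=1}^3J_i+\frac{gh^2}4\sum_kM(t)|\hat\sigma(k)|^2 ,
\end{equation}
where
$$
M(t)=\sum_{i=1}^3t_i^2\big(\psi(t_i^2)-\psi(|t|^2)\big)+\psi(|t|^2)\cos^2|t| .
$$

We first bound $J_i$. If $n(x)$ interfaces cross the segment $[x,x+se_i]$, then $sP_i-D_i(s)$ is the integral of $n(x)-\1\{n(x)\text{ odd}\}\ge(n(x)-1)_+$. The right side counts the complete runs of equal spins within the segment. A run of length at most $h-1$ therefore contributes at least $\int_{h-1}^h(h-s)(s-h+1)\,ds=1/6$ to $J_i$.

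Next, $\psi$ is smooth and positive on $[0,\infty)$, and $\psi'<0$. Indeed, $\psi'(0)=-2/45$, and for $s>0$,
$$
\frac{d}{ds}\psi(s^2)=-\frac{p(2s)}{2s^5},\qquad p(s)=s^2+s\sin s+4\cos s-4 .
$$
Here $p(0)=0$, and $p'(s)/(2+\cos s)=s-3\sin s/(2+\cos s)$ vanishes at $0$ and has derivative $(1-\cos s)^2/(2+\cos s)^2$. So $p(s)>0$ for $s>0$.

It follows that $M\ge0$, and that for $k\in[-\pi,\pi]^3$,
$$
M(t)\ge c\Big(\sum_{i<j}t_i^2t_j^2+\cos^2|t|\Big)\ge c\Big(\sum_{i<j}\sin^2\tfrac{k_i}2\sin^2\tfrac{k_j}2+\cos^2(t_1+t_2+t_3)\Big).
$$
The second inequality is clear for $|t|\le1$. If $|t|\ge1$ and $|t_1|$ is the largest of the $|t_i|$, it follows from $t_1^2\ge1/3$ and $|\cos(t_1+t_2+t_3)|\le|\cos|t||+2|t_2|+2|t_3|$.

For $k\in[-\pi,\pi]^3$, the modulus of $\hat\sigma(k)$ is comparable to that of the discrete Fourier transform of $\sigma$. By \eqref{eq:identity} and the discrete Parseval identity, $H(\sigma)$ is therefore at least $c$ times the total number of
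\begin{itemize}
\item runs shorter than $h$,
\item nonzero mixed second differences $\nabla_i\nabla_j\sigma_x$ with $i\ne j$,
\item sites with $\sigma_{x+(h,h,h)}=\sigma_x$.
\end{itemize}
Suppose that none of these occurs within distance $10h$ of $x$. Then, near $x$, $\sigma$ is a sum of three functions of one coordinate each. As it takes only two values, it depends on a single coordinate. It changes sign under a shift by $h$ and has no run shorter than $h$, so it agrees with a slab state. Thus $x$ is not a defect, and the proposition follows.
\end{proof}

We assume from now on that $g\ge h^{-3}$ and that Proposition \ref{peierls} applies. For a set of sites $A$, let $\sigma^{A,q}$ be equal to $\sigma$ on $A$ and to $q$ elsewhere. The \emph{seam} $\Sigma_q(A)$ is the set of sites that lie within distance $R$ of both $A$ and $A^c$ and do not have type $q$ in $\sigma$.

\begin{corollary}\label{local}
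Let $\sigma$ have finitely many defects, and assume that the seams below are finite. Then
\begin{equation}\label{eq:cut}
H(\sigma^{A,q})\le\sum_{x\in A}\Phi_x(\sigma)+C\,\#\Sigma_q(A).
\end{equation}
If $A^c$ is a finite union of sets $A_j$ at mutual distance greater than $2R$, and $q_j$ are slab states, then
\begin{equation}\label{eq:local}
\sum_{x\in A}\Phi_x(\sigma)\ge c_0\,\#(\cD(\sigma)\cap A)-C\sum_j\#\Sigma_{q_j}(A_j).
\end{equation}
\end{corollary}

\begin{proof}
Let $\tilde\sigma$ be equal to $\sigma$ on $A$ and to $q_j$ on $A_j$. For $x$ outside the seams we have $\Phi_x(\tilde\sigma)=\1_A(x)\Phi_x(\sigma)$, and $x\in\cD(\tilde\sigma)$ if and only if $x\in\cD(\sigma)\cap A$. With a single set $A_1=A^c$ this gives \eqref{eq:cut}. Proposition \ref{peierls}, applied to $\tilde\sigma$, gives \eqref{eq:local}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Screening}\label{sec:screening}

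In this section we show that a configuration can be cut at small cost along a surface near which it has little energy. We choose a multiple $r$ of $2h$, large depending on $h$, and set
$$
\ell=r^{12},\qquad \tau=r^{3/2}\ell,\qquad \epsilon=r^{-1/4}.
$$
The constants $c,C$ do not depend on $r$, whereas $C_r$ may. After $r$ has been chosen, $|m|$ is taken small and $\beta$ large, depending on $r$. In particular, we always have $C_r|m|\le1$ and $C_r\le\beta$.

\emph{Cells} and \emph{blocks} are the cubes of the grids $r\Z^3$ and $\ell\Z^3$, respectively. Two blocks are \emph{adjacent} if their closures meet. Paths, connectedness and distances of blocks refer to this relation. A set $U$ of blocks is identified with its union, and $|U|$ is the number of its blocks. We write $U^+$ for $U$ together with all adjacent blocks, $U^-$ for the blocks of $U$ not adjacent to $U^c$, and $\partial U=U\setminus U^-$.

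A \emph{pair} $(\sigma,\xi)$ consists of a configuration with finitely many defects and a field $\xi\in L^2(\R^3;\R^3)$. Its energy is
$$
\cE(\sigma,\xi)=H(\sigma)+g\|\xi\|_2^2 .
$$
It satisfies \emph{Gauss' law in} $O$ if $\dv\xi=\eta*\sigma-m$ in the interior of $O$.

Put $X(A)=\#(\cD(\sigma)\cap A)+\int_A|\xi|^2\,dx$. A block $B$ is \emph{heavy} if $X(B)>\tau$. It is \emph{regular} if there is no heavy block within distance $2$. The cube of $5^3$ blocks around a regular block contains at most $125\tau$ defects, and these separate sites of different types. By the relative isoperimetric inequality, all but $C\tau^{3/2}\ll\ell^3$ sites of this cube have one and the same type. We call it the \emph{label} of the regular block. Adjacent regular blocks have the same label.

For a random pair, in which $\sigma$ takes finitely many values and $\E\|\xi\|_2^2<\infty$, we write $S(\sigma)$ for the Shannon entropy and
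$$
\cF(\sigma,\xi)=S(\sigma)-\beta\,\E\,\cE(\sigma,\xi).
$$
Let $P$ and $O$ be sets of blocks. A random pair is a \emph{$q$-filling of $P$ relative to $O$} if
\begin{enumerate}
\item[(a)] $\sigma=q$ within distance $\ell/4$ of $P^c$,
\item[(b)] $\dv\xi=\eta*\sigma-m\1_P$ in the interior of $O$,
\item[(c)] $\E\xi=0$ outside $P$.
\end{enumerate}
If $O=\R^3$, we simply speak of a $q$-filling. Mixtures of $q$-fillings of $P$ are again $q$-fillings of $P$.

Independent $q$-fillings of disjoint sets $P_j$ can be \emph{glued}, by setting $\sigma-q=\sum_j(\sigma_j-q)$ and $\xi=\sum_j\xi_j$. By \eqref{eq:arch} this gives a $q$-filling of $\bigcup_jP_j$, and
\begin{equation}\label{eq:glue}
\cF(\sigma,\xi)=\sum_j\cF(\sigma_j,\xi_j).
\end{equation}
Indeed, $S$ and $H$ are additive by (a), and $\E\int\xi_i\cdot\xi_j=\int\E\xi_i\cdot\E\xi_j=0$ for $i\ne j$ by (c). The same is true relative to any $O$.

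We shall use two elementary facts. If $w\in L^2$ is supported in a box of diameter $a$ and has integral zero, then solving the Neumann problem gives a field $\zeta$, supported in the box, with
\begin{equation}\label{eq:neumann}
\dv\zeta=w\ \text{ in }\R^3,\qquad \|\zeta\|_2\le Ca\|w\|_2 .
\end{equation}
Moreover, for every $w\in L^2$,
\begin{equation}\label{eq:smear}
\eta*w-w=\dv\big((\1_{|x|<h}\nabla G)*w\big),\qquad \1_{|x|<h}\nabla G\in L^1 .
\end{equation}

\begin{lemma}\label{screen}
Let $(\sigma,\xi)$ be a pair. Let $Y$ be a finite or cofinite set of blocks such that each block of $\partial Y$ is equal or adjacent to a regular block with label $q$.
\begin{enumerate}
\item There is a union of cells $A$ that contains the $\ell/4$-neighborhood of $Y$, is contained in its $\ell/3$-neighborhood, and satisfies $\#\Sigma_q(A)\le\ell|\partial Y|$.
\item Let $P\supset Y^+$ with $P\setminus Y$ finite, and assume Gauss' law in $O\cap Y^+$. Then there is a $q$-filling $(\sigma',\xi')$ of $P$ relative to $O$, with $\sigma'=\sigma$ on $Y$ and $\sigma'=\sigma^{A,q}$ outside $O$, such that
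$$
\E\,\cE(\sigma',\xi')\le\sum_{x\in A}\Phi_x(\sigma)+g\int_{Y^+}|\xi|^2\,dx+C\epsilon\tau|\partial Y|+C_r|m|\,|P\setminus Y| .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $B\in\partial Y$ let $B^t$ be the $t$-neighborhood of $B$. The shells $B^{t+r}\setminus B^{t-r}$ with $t\in2r\Z\cap[\ell/4,\ell/3]$ are disjoint, and there are at least $c\ell/r$ of them. They lie in the cube of $5^3$ blocks around a regular block with label $q$. By Markov's inequality there is a $t=t_B$ whose shell $S_B$ satisfies
\begin{equation}\label{eq:shell}
\begin{split}
X(S_B)&\le Cr\tau/\ell=Cr^{5/2},\\
\#\{x\in S_B\text{ not of type }q\}&\le Cr\tau^{3/2}/\ell=Cr^{37/4}.
\end{split}
\end{equation}
Let $A=Y\cup\bigcup_{B\in\partial Y}B^{t_B}$. Every cell touching the boundary of $A$ lies in one of the shells $S_B$, and these cells contain the seam. This proves (1).

(2) \emph{The charge to be supplied.} Let $\chi$ be the convolution of $\1_A$ with a fixed mollifier supported in the unit ball. In the interior of $O$,
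$$
\dv(\chi\xi)=\eta*\sigma^{A,q}-m\chi+\kappa_1,\qquad
\kappa_1:=\big(\nabla\chi\cdot\xi+\chi\,\eta*\sigma-\eta*\sigma^{A,q}\big)\1_O .
$$
The term $\nabla\chi\cdot\xi$ is supported within distance $1$ of the boundary of $A$. The function $\chi\,\eta*\sigma-\eta*\sigma^{A,q}$ is bounded by $2$, and by \eqref{eq:arch} it vanishes outside $\Sigma_q(A)$. In each cell these supports have volume at most $Cr^2$. Thus \eqref{eq:shell} and the Schwarz inequality give, for every cell $Q$,
\begin{equation}\label{eq:kappa}
\int_Q|\kappa_1|\le Cr^{9/4},\qquad \int|\kappa_1|\le Cr^{5/4}\ell|\partial Y|,\qquad \int\kappa_1^2\le Cr^{37/4}|\partial Y| .
\end{equation}

The background that remains to be compensated is $m(\1_P-\chi)$, which lives in $P\setminus Y$. For each block $B$ in $(P\setminus Y)\cap O$ pick a cell $Q_B$ touching the center of $B$. Let $\kappa_2$ be constant on each $Q_B$, with integral $m\int_B(1-\chi)$ there, and zero elsewhere. The cells $Q_B$ are far from $A$. Put $\kappa=\kappa_1+\kappa_2$.

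\emph{Random flips.} In every cell $Q$ meeting the support of $\kappa$, each sign of $\sigma^{A,q}$ occupies at least a third of the sites. This is clear if $Q\subset A^c$. If $Q\subset A$, divide $Q$ into cubes of side $2h$. Each of these is neutral unless it consists entirely of defects, and $Q$ contains at most $Cr^{5/2}\ll r^3$ defects.

Let $n_Q$ be the number of sites of $Q$ whose sign is opposite to that of $\int_Q\kappa$. Flip each of them independently with probability $|\int_Q\kappa|/(2n_Q)$, which is less than one by \eqref{eq:kappa}. Call the result $\sigma'=\sigma^{A,q}+\Delta$. The mean $\bar\kappa=\E\Delta$ has the same integral as $\kappa$ over each cell, and $\|\bar\kappa\|_2\le\sqrt3\|\kappa\|_2$.

\emph{The new field.} We apply \eqref{eq:smear} to $\bar\kappa$, then \eqref{eq:neumann} in each cell to $\bar\kappa-\kappa$, and finally \eqref{eq:neumann} in each block of $(P\setminus Y)\cap O$ to $\kappa_2-m(1-\chi)$. This yields a field $\zeta$, supported in $P\setminus Y$, with
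$$
\dv\zeta=\eta*\bar\kappa-\kappa_1-m(\1_P-\chi)\1_O,\qquad \|\zeta\|_2^2\le\ell|\partial Y|+C_rm^2|P\setminus Y| .
$$
Here we used $r^2\cdot r^{37/4}\ll\ell$. Define
$$
\xi'=\chi\xi+\zeta-\nabla G*\eta*(\Delta-\bar\kappa).
$$
Then $\dv\xi'=\eta*\sigma'-m\1_P$ in the interior of $O$, and $\E\xi'=\chi\xi+\zeta$ vanishes outside $P$. Condition (a) and the assertions about $\sigma'$ hold by construction.

\emph{The energy.} A single charged cube has finite Coulomb energy and the flips are independent. So the last term in $\xi'$ has expected squared norm at most $C\int|\kappa|$. Each flip changes $H$ by at most $C$, and the expected number of flips is at most $\int|\kappa|$. The blocks of $Y^+\setminus Y$ are not heavy, so
$$
\|\chi\xi+\zeta\|_2^2\le\int_{Y^+}|\xi|^2\,dx+26\,\epsilon\tau|\partial Y|+(1+\epsilon^{-1})\|\zeta\|_2^2 .
$$
The assertion now follows from \eqref{eq:cut}, \eqref{eq:kappa} and $\epsilon^{-1}\ell\le r^{5/4}\ell=\epsilon\tau$.
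\end{proof}

For a finite set of blocks $U$, let $F_q(U)$ be the supremum of $\cF$ over all $q$-fillings of $U$. By \eqref{eq:glue}, and by the lemma with $Y=\emptyset$,
\begin{equation}\label{eq:super}
F_q(U\cup U')\ge F_q(U)+F_q(U')\ \text{ if }U\cap U'=\emptyset,\qquad F_q(U)\ge-C_r\beta|m|\,|U| .
\end{equation}
Moreover, $F_q$ is invariant under translations by $\ell\Z^3$.

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Different boundary conditions}\label{sec:bc}

We now show that $F_q(U)$ is independent of $q$ up to a boundary term with a small coefficient, for regions $U$ of arbitrary shape. The tool is an auxiliary model with conducting walls.

For a finite set of blocks $V$, let $\Omega_q(V)$ be the set of configurations equal to $q$ outside $V$. For $\sigma\in\Omega_q(V)$ let $\xi_\sigma$ be the field of least norm that satisfies Gauss' law in $V^-$. It vanishes outside $V^-$. Put
$$
Z_q(V)=\sum_{\sigma\in\Omega_q(V)}e^{-\beta\cE(\sigma,\xi_\sigma)},
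$$
and let $\mu_{q,V}$ be the corresponding probability measure. By the Gibbs variational principle,
\begin{equation}\label{eq:var}
\log Z_q(V)\ge\cF(\sigma,\xi)
\end{equation}
for every random pair with $\sigma\in\Omega_q(V)$ that satisfies Gauss' law in $V^-$, with equality for $\mu_{q,V}$. In particular, $F_q(V)\le\log Z_q(V)$.

A \emph{contour} is a connected component of the set of non-regular blocks of $(\sigma,\xi_\sigma)$. Every block of a contour is within distance $2$ of a heavy block of the same contour. Hence, with $c_1=\min\{c_0,h^{-3}\}/500$,
\begin{equation}\label{eq:gain}
c_0\,\#(\cD(\sigma)\cap\Gamma)+g\int_\Gamma|\xi_\sigma|^2\,dx\ge4c_1\tau|\Gamma|
\end{equation}
for every contour $\Gamma$.

If $U$ is a component of $\Gamma^c$, then $U$ and $U^c$ are both connected. Since $\R^3$ is unicoherent, their closures have a connected intersection, and so $\partial U$ is connected. It consists of regular blocks and therefore carries a single label, which we call the label of $U$.

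The \emph{hull} of $\Gamma$ is its union with the bounded components of $\Gamma^c$. Two hulls are either nested, or disjoint and non-adjacent. A contour is \emph{external} if its hull is maximal. A path enters and leaves a hull through the boundary of the unbounded component, where the label is constant. This gives the following rule.
\begin{itemize}
\item[(L)] Suppose that a path meets only contours from a given family of finite contours, and that its endpoints lie outside all hulls of this family. Then the endpoints have the same label.
\end{itemize}
In particular, a block outside all hulls has label $q$.

\begin{proposition}\label{contour}
Let $V$ be a finite set of blocks with connected complement. Then for every $q$ and $\Gamma$,
\begin{equation}\label{eq:contour}
\mu_{q,V}(\Gamma\text{ is an external contour})\le e^{-c_1\beta\tau|\Gamma|}.
\end{equation}
\end{proposition}

The proof is by induction. It rests on the next lemma, which uses the measure in one region $W$ to fill any other region $U$.

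\begin{lemma}\label{leaves}
Suppose that $W\ne\emptyset$ and that $\mu_{q,W}$ satisfies \eqref{eq:contour} for all $\Gamma$. Then for every finite set of blocks $U$,
$$
F_q(U)\ge\frac{|U|}{|W|}\log Z_q(W)-C\epsilon\beta\tau\Big(|\partial U|+\frac{|U|}{|W|}|\partial W|\Big).
$$
\end{lemma}

\begin{proof}
Let $\sigma$ have law $\mu_{q,W}$ and let $\xi=\xi_\sigma$. There are at most $C^n$ connected sets of $n$ blocks whose hull comes within distance $1$ of a given block. Hence a given block lies in some hull with probability at most $\ell^{-3}$. Consequently, the expected number of its sites not of type $q$ is at most $C\tau^{3/2}$.

\emph{Step 1: Energies of blocks.} Let $\omega_B$ be the convolution of $\1_B$ with the normalized characteristic function of $[-\ell/2,\ell/2]^3$, and let
$$
e_B=\E\Big[\sum_x\omega_B(x)\Phi_x(\sigma)+g\int_B|\xi|^2\,dx\Big].
$$
For $P\subset W$, the function $\omega_P=\sum_{B\in P}\omega_B$ equals $1$ on $P^-$ and has Lipschitz constant $C/\ell$. Let $A_s=\{x\in\Z^3:\omega_P(x)>s\}$ for $0<s<1$. A site lies within distance $R$ of both $A_s$ and $A_s^c$ only if it belongs to $(\partial P)^+$, and then only for a set of $s$ of measure at most $C/\ell$. Thus
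\begin{equation}\label{eq:levels}
\int_0^1\E\,\#\Sigma_q(A_s)\,ds\le C\tau^{3/2}\ell^{-1}|\partial P|\le\ell|\partial P| .
\end{equation}
Take $P=W$, apply \eqref{eq:local} to $A_s^c$ and integrate over $s$. This gives
\begin{equation}\label{eq:total}
\sum_{B\in W}e_B\le\E\,\cE(\sigma,\xi)+C\ell|\partial W| .
\end{equation}

\emph{Step 2: Filling a subset of $W$.} We claim that for every $P\subset W$,
\begin{equation}\label{eq:piece}
F_q(P)\ge S(\sigma|_P)-\beta\sum_{B\in P}e_B-C\epsilon\beta\tau|\partial P| .
\end{equation}
Let $d(B)$ be the distance from the block $B$ to $P^c$. Obtain $Y$ from $\{d\ge3\}$ by removing the hulls of those external contours whose hull is not contained in $\{d\ge4\}$. A block of $\partial Y$ either has $d=3$ or is adjacent to a removed hull. In both cases it lies in no hull, so it is regular with label $q$.

If $B\in P\setminus Y^-$ and $d(B)\ge4$, then $B$ is within distance $1$ of the hull of an external contour with at least $d(B)-4$ blocks. By \eqref{eq:contour}, the probability $p_B$ that $B\notin Y^-$ is at most $Ce^{-d(B)}$. At most $(2d+1)^3|\partial P|$ blocks have $d(B)=d$, and therefore
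\begin{equation}\label{eq:pB}
\E|P\setminus Y^-|\le\sum_{B\in P}\sqrt{p_B}\le C|\partial P| .
\end{equation}

Since $Y^+\subset P^-\subset W^-$, Lemma \ref{screen} applies with $O=\R^3$ to each value of $\sigma$. After mixing over $\sigma$ it yields a $q$-filling $(\sigma',\xi')$ of $P$. As $\sigma'=\sigma$ on $Y$, Fano's inequality in each block gives
$$
S(\sigma|_P)\le S(\sigma')+\sum_{B\in P}S\big(\sigma|_B\,\big|\,\sigma'\big)\le S(\sigma')+C\ell^3\sum_{B\in P}\sqrt{p_B}.
$$
The set $A$ of Lemma \ref{screen} is contained in every $A_s$. Applying \eqref{eq:local} to $A_s\setminus A$ and integrating over $s$, we find
$$
\sum_{x\in A}\Phi_x(\sigma)\le\sum_x\omega_P(x)\Phi_x(\sigma)+C\ell|\partial Y|+C\int_0^1\#\Sigma_q(A_s)\,ds .
$$
Together with \eqref{eq:levels}, \eqref{eq:pB} and the energy bound of Lemma \ref{screen}, this proves \eqref{eq:piece}.

\emph{Step 3: A random partition.} Give the translates $W+z$, $z\in\ell\Z^3$, independent priorities, uniformly distributed in $[0,1]$. Assign each block to the translate of highest priority that contains it. Let $P_z$ be the set of blocks of $U$ assigned to $W+z$, and write $\langle\cdot\rangle$ for the average over the priorities. The sets $P_z$ partition $U$.

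Each block is contained in $|W|$ translates, and each of these is equally likely to win. Hence, for every $B\in W$,
$$
\sum_z\big\langle\1\{B\in P_z-z\}\big\rangle=\frac{|U|}{|W|} .
$$
Shearer's inequality \cite{CGFS}, in its weighted form \cite{MT}, states the following. If subsets $P\subset W$ with nonnegative weights $w_P$ cover each element with total weight $\lambda$, then $\sum_Pw_PS(\sigma|_P)\ge\lambda S(\sigma|_W)$. Therefore
$$
\Big\langle\sum_z\Big(S(\sigma|_{P_z-z})-\beta\sum_{B\in P_z-z}e_B\Big)\Big\rangle\ge\frac{|U|}{|W|}\Big(S(\sigma)-\beta\sum_{B\in W}e_B\Big).
$$

Two adjacent blocks are assigned differently only if, among the translates containing at least one of them, the one of highest priority contains exactly one. This has probability at most $2|\partial W|/|W|$. Thus
$$
\Big\langle\sum_z|\partial P_z|\Big\rangle\le|\partial U|+52\,\frac{|U|}{|W|}|\partial W| .
$$
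By \eqref{eq:super}, $F_q(U)\ge\sum_zF_q(P_z-z)$. We insert \eqref{eq:piece}, average, and use \eqref{eq:total} and the equality case of \eqref{eq:var}. This gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contour}]
For $V=\emptyset$ there are no contours. Assume the assertion for all sets with fewer blocks than $V$. Fix $\Gamma$ and labels for the components of $\Gamma^c$. Let $\mathcal A$ be the event that $\Gamma$ is an external contour with these labels, and assume that it is nonempty. Let $U_1,\ldots,U_n$ be the components with labels $q_j\ne q$, and let $Y$ be the union of the other components. By (L), the unbounded component is part of $Y$.

In the blocks within distance $2$ of $\partial U_j$ most sites have type $q_j$, so these blocks belong to $V$. Since $V^c$ is connected and unbounded and does not meet $\partial U_j$, it does not meet $U_j$. Hence $U_j^+\subset V$. In particular, $U_j\subset V^-$ and $|U_j|<|V|$.

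Let $\sigma$ have law $\mu_{q,V}(\cdot\,|\mathcal A)$ and let $\xi=\xi_\sigma$. We apply Lemma \ref{screen} to $Y^-$, with $P=Y\cup\Gamma$ and $O=V^-$. This gives a set $A_0\subset Y$ and a $q$-filling $(\sigma',\xi')$ of $Y\cup\Gamma$ relative to $V^-$, with $\sigma'\in\Omega_q(V)$.

Part (1) of the lemma, applied to $U_j^-$ and $q_j$, gives sets $A_j\subset U_j$. A translation by less than $2h$ turns $q_j$ into a state $q_j'$ obtained from $q$ by permuting the coordinates. Let $(\sigma_j,\xi_j)$ be the pair $(\sigma^{A_j,q_j},\xi\1_{U_j})$ translated in this way. Then $\sigma_j\in\Omega_{q_j'}(U_j)$, and Gauss' law holds in $U_j^-$.

The sets $A_0,\ldots,A_n$ are at mutual distance at least $\ell$, and the complement of their union contains $\Gamma$. We apply \eqref{eq:local} to this complement and \eqref{eq:cut} to $A_1,\ldots,A_n$. All boundary terms involve at most $C|\Gamma|$ blocks. Using \eqref{eq:gain} we obtain
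\begin{equation}\label{eq:decouple}
\E\,\cE(\sigma,\xi)\ge\E\,\cE(\sigma',\xi')+\sum_j\E\,\cE(\sigma_j,\xi_j)+(4c_1-C\epsilon)\tau|\Gamma| .
\end{equation}
The configuration $\sigma$ is determined by $\sigma'$, the $\sigma_j$ and its restriction to $\Gamma^+$, so
$$
S(\sigma)\le S(\sigma')+\sum_jS(\sigma_j)+27\ell^3|\Gamma| .
$$
If $r$ and then $\beta$ are large, these two bounds and \eqref{eq:var} imply
$$
\log\big(\mu_{q,V}(\mathcal A)Z_q(V)\big)=\cF(\sigma,\xi)\le\cF(\sigma',\xi')+\sum_j\log Z_{q_j'}(U_j)-3c_1\beta\tau|\Gamma| .
$$

By symmetry, $Z_{q_j'}(U_j)=Z_q(W_j)$, where $W_j$ is the image of $U_j$ under a permutation of the coordinates. The set $W_j$ has connected complement and fewer blocks than $V$. By the induction hypothesis and Lemma \ref{leaves} with $U=U_j$ and $W=W_j$,
$$
\log Z_{q_j'}(U_j)\le F_q(U_j)+C\epsilon\beta\tau|\partial U_j| .
$$
Finally, we glue independent $q$-fillings of the $U_j$ to $(\sigma',\xi')$. The result is admissible in \eqref{eq:var}, so
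$$
\cF(\sigma',\xi')+\sum_jF_q(U_j)\le\log Z_q(V).
$$
Since $\sum_j|\partial U_j|\le26|\Gamma|$, we conclude that $\mu_{q,V}(\mathcal A)\le e^{-2c_1\beta\tau|\Gamma|}$, provided $r$ is large. None of the requirements on $r$ and $\beta$ depends on $V$. Summing over the at most $(6h)^{26|\Gamma|}$ choices of labels completes the induction.
\end{proof}

Let $W_n$ now denote a cube of $n^3$ blocks, and put
$$
f=\limsup_{n\to\infty}n^{-3}\log Z_q(W_n).
$$
Changing $q$ changes $H$ by $O(n^2)$ and does not affect $\xi_\sigma$, so $f$ is independent of $q$. By \eqref{eq:super}, $-C_r\beta|m|\le f\le\ell^3\log2$.

\begin{corollary}\label{twosided}
For every slab state $q$ and every finite set of blocks $U$,
$$
\big|F_q(U)-f|U|\big|\le C\epsilon\beta\tau|\partial U| .
$$
\end{corollary}

\begin{proof}
The lower bound on $F_q(U)$ follows from Lemma \ref{leaves} with $W=W_n$ and $n\to\infty$. For the upper bound, place $k_n$ disjoint translates of $U$ in $W_n$, with $\liminf k_n/n^3>0$. Apply the lower bound to the rest of $W_n$. By \eqref{eq:super},
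$$
\log Z_q(W_n)\ge k_nF_q(U)+f\,(n^3-k_n|U|)-C\epsilon\beta\tau\,(k_n|\partial U|+n^2).
$$
Dividing by $k_n$ and letting $n\to\infty$ gives the claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The thermodynamic limit}\label{sec:td}

We return to the measure $\PP_L$. The symbols $O$ and $o$ refer to $L\to\infty$ with all other parameters fixed.

\begin{lemma}\label{lower}
With or without the volume constraint,
$$
\log Z_L\ge-\beta e'L^3+f\,(L/\ell)^3-o(L^3).
$$
\end{lemma}

\begin{proof}
It suffices to treat the constrained case. Fix $q$, $n$ and a $q$-filling of $W_n$ with $\cF\ge F_q(W_n)-1$. Tile a cube $V'\subset\Lambda$ with translates of $W_n$, in such a way that the frame $\Lambda\setminus V'$ has thickness between $n\ell$ and $2n\ell$ on all sides. Glue independent copies of the filling to a $q$-filling $(\sigma^0,\xi)$ of $V'$.

Let $\sigma=\sigma^0$ in $V'$. In the frame we take independent spins, with means $\bar\sigma$ to be chosen. By \eqref{eq:arch},
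$$
\eta*u=\dv\xi+\eta*(\sigma\1_{\Lambda\setminus V'})-\kappa,\qquad \kappa=-\eta*(q\1_{V'})+m(\eta*\1_\Lambda-\1_{V'}).
$$
The first term in $\kappa$ is bounded by $1$ and supported within distance $h$ of the boundary of $V'$. The second is bounded by $|m|$ and supported within distance $h$ of the frame.

Partition the $h$-neighborhood of the frame into $O(L^2)$ lattice boxes with sides between $100h$ and $200h$. In each box, $\int|\kappa|$ is less than the number of sites of the frame. So we can choose $\bar\sigma$, with values in $[-1,1]$, such that $\bar\sigma\1_{\Lambda\setminus V'}-\kappa$ has integral zero over each box. By \eqref{eq:neumann} and \eqref{eq:smear}, $\eta*(\bar\sigma\1_{\Lambda\setminus V'})-\kappa$ is the divergence of a compactly supported field of squared norm $O(L^2)$. The fluctuations of the spins in the frame have expected Coulomb energy $O(L^2)$. Since $\E\|\xi\|_2^2=O(L^3)$, it follows that
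$$
\E\|\eta*u\|_{-1}^2\le\E\|\xi\|_2^2+o(L^3).
$$

The mean of $\eta*u$ is the divergence of a compactly supported field. Hence the total charge $\int u=2(|E|-\rho L^3)$ has mean zero. By independence, its variance is $O(L^3)$. Thus $k=\big||E|-N_L\big|$ satisfies $\E k^2=o(L^4)$.

To enforce the constraint, flip $k$ spins chosen uniformly among those of the sign in excess. There are at least $cL^3$ such spins. The added charge therefore has expected Coulomb energy at most $C\,\E(k+k^2/L)=o(L^3)$. The local energy changes by at most $Ck$, and the entropy decreases by at most $C(1+\E k)\log L$. The Gibbs variational principle and \eqref{eq:split} now give
$$
\log Z_L\ge-\beta e'L^3+(L/\ell)^3\,n^{-3}\big(F_q(W_n)-1\big)-o(L^3).
$$
By Corollary \ref{twosided}, $n^{-3}F_q(W_n)\to f$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: The density of defects.} Let $V$ be the largest cube of blocks in $\Lambda$ with a corner at the origin, and fix $q$. Sample a configuration from $\PP_L$, replace it by $q$ outside $V$, and call the result $\sigma\in\Omega_q(V)$. This changes the entropy, the local energy and the number of sites of each type by $O(L^2)$. A field with divergence $\eta*u$ satisfies Gauss' law for $\sigma$ in $V^-$. Therefore \eqref{eq:split} and Lemma \ref{lower} imply
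\begin{equation}\label{eq:almost}
\cF(\sigma,\xi_\sigma)\ge f|V|-o(L^3).
\end{equation}
Since $S(\sigma)\le L^3$ and $f\ge-C_r\beta|m|$, Proposition \ref{peierls} gives
\begin{equation}\label{eq:defects}
\E\,\#\cD(\sigma)\le C_r\theta L^3+o(L^3).
\end{equation}

\emph{Step 2: Large contours are rare.} For the rest of the proof we declare all blocks outside $V^-$ to be heavy. This only reduces the set of regular blocks, so Lemma \ref{screen} and (L) remain valid. There is now exactly one infinite contour.

The \emph{size} of a contour is the longest side, counted in blocks, of the smallest box containing it. For $D\in\N$ let $\Gamma_D$ be the union of all contours of size at least $D$, including the infinite one. We claim that
\begin{equation}\label{eq:large}
\E|\Gamma_D\cap V|\le e^{-\beta D}|V|+o(L^3).
\end{equation}

Let $U_j$ be the components of the complement of $\Gamma_D$. They are contained in $V^-$. A block of $\partial U_j$ is regular. It cannot lie in the hull of a contour of size less than $D$, because that hull would then contain an adjacent contour of size at least $D$. By (L), applied to paths in $U_j$, the set $\partial U_j$ carries a single label $q_j$.

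Let $Z(\Gamma,(q_j))$ be the part of $Z_q(V)$ that comes from configurations with $\Gamma_D=\Gamma$ and with these labels. Condition $\mu_{q,V}$ on this event and apply Lemma \ref{screen} to each $U_j^-$, with $P=U_j$ and $O=\R^3$. This gives sets $A_j\subset U_j$ and $q_j$-fillings of the $U_j$. As in \eqref{eq:decouple}, we apply \eqref{eq:local} to the complement of $\bigcup_jA_j$. Inequality \eqref{eq:gain} holds with $|\Gamma\cap V|$ on the right side, up to an error $O(L^2)$ from the blocks that were declared heavy. The configuration is determined by the fillings and by its restriction to $\Gamma^+\cap V$. We obtain
\begin{align*}
\log Z(\Gamma,(q_j))&\le\sum_jF_{q_j}(U_j)-3c_1\beta\tau|\Gamma\cap V|+O(L^2)\\
&\le f|V|-2c_1\beta\tau|\Gamma\cap V|+O(L^2).
\end{align*}
In the second line we used Corollary \ref{twosided}, $\sum_j|\partial U_j|\le26|\Gamma\cap V|$ and $f\ge-\beta$.

There are at most $C^{|\Gamma\cap V|}$ choices of labels. For large $L$, each component of $\Gamma\cap V$ has at least $D$ blocks. Since $c_1\tau$ and $\beta$ are large,
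\begin{align*}
\sum_{\sigma\in\Omega_q(V)}e^{|\Gamma_D\cap V|-\beta\cE(\sigma,\xi_\sigma)}
&\le e^{f|V|+O(L^2)}\sum_\Gamma e^{-2\beta|\Gamma\cap V|}\\
&\le\exp\Big(f|V|+O(L^2)+|V|\sum_{n\ge D}C^ne^{-2\beta n}\Big).
\end{align*}
By the Gibbs variational principle, the logarithm of the left side is at least $\E|\Gamma_D\cap V|+\cF(\sigma,\xi_\sigma)$. Together with \eqref{eq:almost} this proves \eqref{eq:large}.

\emph{Step 3: Conclusion.} Fix $y$ and $D$. Join the blocks containing $x$ and $x+y$ by a shortest path. In a regular block without defects, the type of every site is the label of the block. By (L), the sites $x$ and $x+y$ therefore have the same type unless one of the following happens:
\begin{enumerate}
\item[(i)] one of the two blocks contains a defect,
\item[(ii)] one of them lies in the hull of a contour of size less than $D$,
\item[(iii)] the path meets $\Gamma_D$.
\end{enumerate}
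We bound the expected fraction of sites $x\in\Lambda$ in each case, up to $o(1)$. For (i) it is at most $C_r\theta$, by \eqref{eq:defects}. The hull of a contour $\Gamma$ of size $d$ has at most $d^2|\Gamma|$ blocks. So, by \eqref{eq:large}, the fraction for (ii) is at most $2\sum_{d\ge1}d^2e^{-\beta d}\le C/\beta$. For (iii) it is at most $C(1+|y|)^3e^{-\beta D}$.

We let $L\to\infty$ and then $D\to\infty$. Since $r$ depends only on $h$, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bragg}]
(1) If $x$ and $x+y$ have the same type, and the slabs of this type are normal to $e_i$, then the average of $\sigma_{x+z}\sigma_{x+y+z}$ over $z\in\{0,\ldots,2h-1\}^3$ equals $T(y_i)$. The measure $\PP_L$ is invariant under permutations of the coordinates, so the three orientations have the same expected density. The assertion now follows from \eqref{eq:main}.

(2) The measure $\PP$ is invariant under translations and permutations of the coordinates. By the ergodic theorem, the density $d_q$ of the sites of type $q$ exists almost surely and is invariant under $2h\Z^3$. By \eqref{eq:main}, any two sites have the same type with $\PP$-probability at least $1-C\theta$. Averaging over both sites gives
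$$
\E\max_qd_q\ge\E\sum_qd_q^2\ge1-C\theta .
$$
The events $\{d_q>1/2\}$ are disjoint. By symmetry they have equal probabilities, and these add up to at least $1-2C\theta$. Let $\PP_q$ be $\PP$ conditioned on $\{d_q>1/2\}$. If $\theta$ is small, the $\PP_q$-expectation of $1-d_q$ is at most $2C\theta$. Since $\PP_q$ is $2h\Z^3$-periodic, it follows that $\PP_q(\sigma_x\ne q_x)\le2(2h)^3C\theta$ for every $x$.
\end{proof}

\end{document}
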